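\documentclass[10pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Shell}{\mathrm{Shell}}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Tightness of critical and supercritical Liouville first passage percolation in every dimension}
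\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liouville first passage percolation is the random metric on $\R^d$ obtained by weighting lengths by $e^{\xi h}$, where $h$ is a regularized log-correlated Gaussian field. In the plane it has a non-degenerate scaling limit for every $\xi>0$. For $d\ge3$, Ding, Gwynne and Zhuang constructed subsequential limits in the subcritical phase and left the critical and supercritical phases open. We treat every $d\ge2$ and every $\xi>0$. The rescaled metrics converge almost surely along subsequences, and each limit is a complete geodesic metric, finite away from a set of singular points. We also prove that the set-to-set distance exponent exists and that the point-to-point exponent is its positive part. The proof views the field as a white noise on the hyperbolic half-space. Mass transport within each level and invariance by dilations give a recursive inequality for the cost of joining two paths, which replaces the planar Russo--Seymour--Welsh estimates.
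\end{abstract}

\section{Introduction}

Much of the theory of planar random metrics rests on one topological fact: two paths crossing a rectangle in perpendicular directions must meet. Short paths can therefore be joined at no cost. From dimension three on, two short paths may miss each other, and joining them could be far more expensive than travelling along them. We show that this does not happen for the metrics built from a log-correlated Gaussian field.

Let $d\ge2$. Let $\mathfrak K:\R^d\to[0,\infty)$ be smooth, radial and supported in a ball $B(0,r_0)$, with $\int\mathfrak K^2=1$. Given a white noise $W$ on $H=\R^d\times(0,\infty)$, put
\[
h_{s,t}(z)=\int_{\R^d}\int_{e^{-t}}^{e^{-s}}\mathfrak K\Big(\frac{x-z}{y}\Big)\,y^{-\frac{d+1}2}\,W(dx,dy),\qquad h_t=h_{0,t}.
\]
\emph{Liouville first passage percolation} (LFPP) with parameter $\xi>0$ is the family of metrics
\[
D_t(z,z')=\inf_{P:z\to z'}\ell_t(P),\qquad \ell_t(P)=\int e^{\xi h_t(P(u))}|P'(u)|\,du .
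\]
We write $D_t(\cdot,\cdot\,;U)$ when the paths must stay in $U$. Let $\lambda_t$ be the median of $D_t(0,e_1;(-2,2)^d)$. By \cite[Proposition 1.1]{DGZ}, there is $Q=Q(\xi)$ such that $\lambda_t=e^{-(1-\xi Q)t+o(t)}$ along $t\in(\log2)\N$. The model is called subcritical, critical or supercritical according as $Q$ is larger than, equal to or smaller than $\sqrt{2d}$.

The planar case is well understood. Subcritical tightness is due to Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF}, and Gwynne and Miller \cite{GM} proved that the limit, the Liouville quantum gravity metric, is unique. Ding and Gwynne proved tightness \cite{DG}, and later uniqueness \cite{DG2}, for all $\xi$. In the supercritical phase the limit $D$ has \emph{singular points}, that is, points $z$ with $D(z,z')=\infty$ for all $z'\neq z$. Convergence then takes place in the sense of lower semicontinuous functions: $f_i\to f$ if $\liminf f_i(p_i)\ge f(p)$ whenever $p_i\to p$, and if for each $p$ some sequence $p_i\to p$ has $f_i(p_i)\to f(p)$.

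For $d\ge3$, Ding, Gwynne and Zhuang \cite[Theorem 1.2]{DGZ} proved that $\lambda_t^{-1}D_t$ is tight, with non-degenerate limits, when $Q>\sqrt{2d}$. Contreras Hip and Zhuang \cite{CZ} established axioms and estimates for the limits in the same phase. The other phases are posed as an open problem in \cite[Remark 1.3 and Section 7]{DGZ}. It was then found in \cite{thick} that, for large $d$ and large $\xi$, the exponent of set-to-set distances is negative if it exists. This suggested a further phase with no planar counterpart. To our knowledge, no non-degenerate limit had been constructed for any $d\ge3$ and $Q\le\sqrt{2d}$.

Our first result covers all these cases. Let $\mathfrak c_t$ be the median of $D_t(\partial B(0,1),\partial B(0,2))$.

\begin{theorem}\label{T:tight}
Let $d\ge2$ and $\xi>0$.\\
(i) If $U$ is open and connected, and $K_1,K_2\subset U$ are disjoint compact sets with non-empty interiors, then the variables $\log\big(\mathfrak c_t^{-1}D_t(K_1,K_2;U)\big)$, $t\ge0$, are tight.\\
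(ii) Every sequence $t_i\to\infty$ has a deterministic subsequence along which $\mathfrak c_t^{-1}D_t$ converges almost surely in the sense of lower semicontinuous functions.\\
(iii) Almost surely, the limit $D$ is a complete metric on $\R^d$ with values in $[0,\infty]$. Its non-singular points are dense, and any two of them are joined by a geodesic of finite length.
\end{theorem}

The space of lower semicontinuous functions is compact, so the substance of the theorem is that the limits are neither zero nor infinite and satisfy the triangle inequality. By (ii), they are also measurable functions of $W$. Whether the limit depends on the subsequence is a separate question, which we do not address.

Our second result identifies the normalization and the singular points.

\begin{theorem}\label{T:exp}
For all $d\ge2$ and $\xi>0$ there is $q=q(\xi)\in\R$ with the following properties.\\
(i) We have $\log\mathfrak c_t=-(1-\xi q)t+O(t^{3/4})$ and $Q=\max(q,0)$. If $Q>0$, then $\lambda_t/\mathfrak c_t$ stays bounded away from $0$ and $\infty$, so Theorem \ref{T:tight} holds with $\lambda_t$ in place of $\mathfrak c_t$.\\
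(ii) Let $D$ be a limit as above. Almost surely, every $z$ with $\limsup_k h_k(z)/k>q$ is singular, and every $z$ with $\limsup_k h_k(z)/k<q$ is non-singular. The singular set is dense if $q<\sqrt{2d}$. It has zero Lebesgue measure if $q>0$ and full Lebesgue measure if $q<0$.
\end{theorem}

The reason for (ii) is that crossing a ball of radius $e^{-k}$ around $z$ costs about $\mathfrak c_t\,e^{\xi(h_k(z)-qk)}$. In the phase $q<0$ suggested by \cite{thick}, a geodesic metric thus still exists, but it lives on a dense set of measure zero.

The idea of a contraction across levels is suggested by Flammant's study of the hyperbolic Directed Spanning Forest \cite{Flammant}. He cuts the half-space $H$ into horizontal levels, uses the Mass Transport Principle on $\R^d$, and compares levels by dilations. This bounds the rescaled fluctuations of trajectories by the iterates of a function $s\mapsto e^{-\delta}s+Cs^{d/(p+d)}$, a contraction plus a sublinear term. LFPP has the same symmetries, since $y^{-(d+1)/2}W$ is a white noise for the hyperbolic volume. We prove a recursion of a similar form for the ratio between the cost of joining two paths and the cost of a shortest crossing. If this ratio is at most $g$ up to level $t$, with $g$ large, we show that at level $t$ it is at most
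\begin{equation}\label{E:phi}
\varphi(g)=12e^{-m/2}g+2\exp\big(m(\log g)^{2/3}\big),
\end{equation}
where $m$ is a large constant. The contraction comes from joining paths at scale $e^{-m}$, near points where the field is almost minimal. The sublinear term comes from mass transport, which makes the influence of each small box small.

Several other ingredients are borrowed. Bounding a ratio of quantiles in terms of itself through a variance estimate is the method of \cite{DD,DDDF}. Percolation and chaining across scales are used as in \cite{DGZ}. Shortcuts in concentric annuli are a standard planar tool \cite{GM,DG}. The combination of Talagrand's hypercontractive inequality \cite{Talagrand} with an average over translations is due to Benjamini, Kalai and Schramm \cite{BKS}. Variance bounds were used to prove measurability of limiting metrics in \cite{local}.

\bigbreak

Section \ref{S:settings} introduces the ratio to be bounded and the estimates that follow from a bound on it. Section \ref{S:MT} contains the tools for the variance estimate. Section \ref{S:control} proves the recursive inequality. Theorems \ref{T:tight} and \ref{T:exp} are deduced in Sections \ref{S:tight} and \ref{S:exp}. Two preliminary proofs are postponed to the Appendix. No earlier tightness result is used.

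\section{Definitions and general settings}\label{S:settings}

The letters $j,k,m,n$ denote non-negative integers. Constants $c,C$ may depend on $d,\xi,\mathfrak K$ and on the fixed data of a statement, but never on $t$, $g$ or $m$. We put
\[
\kappa=\xi\sqrt{2d},\qquad \eps=\min(1,\kappa)/100,\qquad \rho=2\sqrt d+7 .
\]
Paths are Lipschitz. The \emph{reach} of a path is its largest Euclidean distance from its starting point. We write $\ell_t(P;A)$ for the length of the part of $P$ in $A$, and $\ell_{s,t},D_{s,t}$ for the lengths and distances built from $h_{s,t}$.

\subsection{The field and the half-space}

The variance of $h_{s,t}(z)$ is $t-s$. The field is smooth in $z$ and jointly continuous. We use three further facts.

\emph{Invariance.} If $S$ is a similarity of $\R^d$ with ratio $e^\delta$, then $(h_{s+\delta,t+\delta}\circ S^{-1})_{s,t}$ has the law of $(h_{s,t})_{s,t}$.

\emph{Locality.} The restriction of $h_{s,t}$ to a set $A$ depends only on the noise at points $(x,y)$ with $\dist(x,A)\le r_0e^{-s}$ and $e^{-t}<y\le e^{-s}$.

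\emph{Thick points.} If $|\alpha|<\sqrt{2d}$, then almost surely $\{z:h_k(z)/k\to\alpha\}$ is dense. Indeed, the Gaussian multiplicative chaos with parameter $\alpha$ charges every ball and is carried by this set \cite{Kahane,RV}.

\subsection{Thin points, quantiles and good sites}

\begin{definition}[Thin points]
A point $z$ is \emph{$\beta$-thin from level $j$} if $\xi h_{j,j+k}(z)\le\beta-(\kappa-2\eps)k$ for all $k$. When $j=0$ we just say \emph{$\beta$-thin}.
\end{definition}

Taking $\alpha=-(\kappa-\eps)/\xi$ above, we see that a given ball contains a $\beta$-thin point with probability tending to $1$ as $\beta\to\infty$. Let $\eta_0>0$ be a small constant, chosen below. Fix $\beta_0$ such that $[-\frac12,\frac12]^d$ contains a $\beta_0$-thin point with probability at least $1-\eta_0$. Let $T^j$ be the set of points that are $\beta_0$-thin from level $j$. With $\sup\emptyset=0$, define
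\begin{align*}
Y_t&=\inf\{\ell_t(P):P\text{ starts in }[-\tfrac12,\tfrac12]^d\text{ and has reach at least }1\},\\
X_t&=\sup\{D_t(x,y;B(0,20\rho)):x,y\in(T^0\cup T^1)\cap\overline B(0,2\sqrt d)\},
\end{align*}
and the quantiles
\[
a_t=\sup\{a:\PP[Y_t<a]\le\eta_0\},\qquad b_t=\inf\{b:\PP[X_t\le b]\ge1-\eta_0\}.
\]
Note that $\PP[Y_t\le a_t]\ge\eta_0$. On a fixed ball $\E\sup|h_t|\le C(t+1)$ by Dudley's bound, so
\begin{equation}\label{E:apriori}
a_t,\ a_t^{-1},\ b_t\le e^{C(t+1)} .
\end{equation}
For $g\ge1$, we call $\mathcal H(t,g)$ the hypothesis that $b_s\le g\,a_s$ for all $s\in[0,t]$.

The \emph{sites of level $k$} are the points of $e^{-k}\Z^d$. Each is the center of a closed cube of side $e^{-k}$. Two sites are \emph{adjacent} if their cubes meet, and a \emph{chain} is a sequence of distinct, successively adjacent sites.

\begin{definition}[Good sites]
Given $t\ge k$, a site $v$ of level $k$ is \emph{good} if the following hold, and \emph{bad} otherwise.\\
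(a) Every path $P$ starting in its cube with reach at least $e^{-k}$ has $\ell_{k,t}(P)\ge e^{-k}a_{t-k}$.\\
(b) For $x,y\in(T^k\cup T^{k+1})\cap\overline B(v,2\sqrt d\,e^{-k})$, we have $D_{k,t}(x,y;B(v,20\rho e^{-k}))\le e^{-k}b_{t-k}$.\\
(c) Its cube meets $T^k$.
\end{definition}

By invariance, a site is bad with probability at most $3\eta_0$. By locality, the range of dependence within a level, in lattice units, depends only on $d$ and $r_0$. Counting chains, we can therefore fix $\eta_0$ so small that, for all $n\ge1$,
\begin{equation}\label{E:peierls}
\PP[\text{a chain of $n$ bad sites starts at a given site}]\le e^{-(d+1)n}.
\end{equation}

\subsection{Preliminary properties}

The natural unit of length at level $k\le t$ near $z$, and the cost of descending to $z$ from that level, are
\[
w_k(z)=e^{-k}a_{t-k}\,e^{\xi h_k(z)},\qquad \Psi_k(z)=\sum_{k\le i\le t}e^{2i^{3/4}}w_i(z).
\]
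Let $\Reg_t(j,R)$ be the event that, for all $k\ge j$ and $z\in B(0,R)$:
\begin{itemize}
\item[(R1)] $\xi|h_k(z)|\le(\kappa+\eps)k$;
\item[(R2)] $\xi|h_s(z')-h_k(z)|\le k^{3/4}$ whenever $k\le s\le k+\log k$ and $|z'-z|\le k^6e^{-k}$;
\item[(R3)] if $k\le t$, no chain of $k$ bad sites of level $k$ lies in $B(0,R+1)$.
\end{itemize}
Here $j$ always exceeds a large constant, so that powers of $k$ are absorbed by $e^{k^{3/4}}$, and multiples of $k^{3/4}$ by $\eps k$. The next two statements are proved in the Appendix.

\begin{lemma}\label{L:reg}
For each $R$, $\PP[\Reg_t(j,R)]\to1$ as $j\to\infty$, uniformly in $t$.
\end{lemma}

\begin{proposition}\label{P:chain}
On $\Reg_t(j,R)$, let $j\le k\le t$ and $z,z'\in B(0,R)$. Then
\begin{equation}\label{E:lower}
D_t\big(z,\partial B(z,k^2e^{-k})\big)\ge e^{-k^{3/4}}w_k(z).
\end{equation}
If $\mathcal H(t,g)$ holds, there are points $o_k(z)\in B(z,k^2e^{-k})$ such that, whenever $|z-z'|\le k^5e^{-k}$,
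\begin{align}
D_t\big(o_k(z),o_k(z');B(z,2k^6e^{-k})\big)&\le g\,e^{2k^{3/4}}w_k(z),\label{E:hub}\\
D_t\big(z,z';B(z,2k^6e^{-k})\big)&\le g\,\big(\Psi_k(z)+\Psi_k(z')\big).\label{E:upper}
\end{align}
\end{proposition}

To use \eqref{E:upper} we need points where $\Psi_k$ is small. Every path contains many of them.

\begin{lemma}\label{L:access}
Let $P\subset B(0,R)$ have reach at least $r$. For $u\in[0,r]$, let $\zeta(u)$ be its first point at distance $u$ from its start. There is a function $M$ on $[0,r/2]$ with $\Leb\{M>s\}\le C\ell_t(P)/s$ for all $s>0$, such that on $\Reg_t(j,R)$,
\[
w_k(\zeta(u))\le e^{-(1-\eps)k}M(u),\qquad \Psi_k(\zeta(u))\le e^{-k/2}M(u),
\]
for all $j\le k\le t$ with $k^2e^{-k}\le r/2$.
\end{lemma}

\begin{proof}
Let $f(u)$ be the $\ell_t$-length of $P$ up to $\zeta(u)$, and $M(u)=\sup_{0<v\le r/2}(f(u+v)-f(u))/v$. The tail bound is the Hardy--Littlewood maximal inequality. Since $|\zeta(u+v)-\zeta(u)|\ge v$, \eqref{E:lower} gives $e^{-k^{3/4}}w_k(\zeta(u))\le k^2e^{-k}M(u)$. Both estimates follow.
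\end{proof}

Thin points have the same property.

\begin{lemma}\label{L:a}
(i) If $|s-t|\le1$, then $a_s\le Ca_t$.\\
(ii) For $k\le t$, we have $e^{-k}a_{t-k}\le Ce^{(\kappa-1+3\eps)k}a_t$. Hence every $\beta$-thin point $z$ satisfies
\begin{equation}\label{E:thin}
\Psi_k(z)\le Ce^{\beta-2k/3}a_t .
\end{equation}
(iii) For $R\in\N$ and $\eta>0$ there is $R'$ such that $\PP[D_t(B(0,R),\partial B(0,R'))\ge Ra_t]\ge1-\eta$ for all $t$.
\end{lemma}

\begin{proof}
Fix $j$ such that $\Reg_t(j,\rho)$ has probability at least $1-\eta_0/4$ for all $t$. Choose, as a function of $h_t$, a path $P$ of reach $1$ as in the definition of $Y_t$, with $\ell_t(P)\le2Y_t$.

(i) Put $t'=s+j$. By independence, $\E[\ell_{t'}(P)\mid h_t]\le CY_t$, so $\PP[Y_{t'}\le C'a_t]\ge\eta_0/2$. On $\Reg_{t'}(j,\rho)$, \eqref{E:lower} and (R1) give $Y_{t'}\ge c\,a_s$. The two events intersect.

(ii) By (i) we may assume $k\ge j$. Work on the non-empty event $\{Y_t\le a_t\}\cap\Reg_t(j,\rho)$. The path $P$ contains at least $e^k/(2k^2)$ successive pieces of reach $k^2e^{-k}$. By \eqref{E:lower} and (R1), each has length at least $e^{-(\kappa+2\eps)k}e^{-k}a_{t-k}$. Their total length is at most $2a_t$, which gives the first claim. At a $\beta$-thin point we get $w_i(z)\le Ce^{\beta-(1-5\eps)i}a_t$, and \eqref{E:thin} follows.

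(iii) Let $R'=R+2Rn$. For large $n$, \eqref{E:peierls} shows that with probability at least $1-\eta$, every connected subset of $B(0,R')$ of diameter at least $n$ meets a good cube of level $0$. A path from $B(0,R)$ to $\partial B(0,R')$ crosses $R$ successive shells of width $2n$. It meets a good cube in the first half of each crossing, and then pays $a_t$ before the end of that crossing.
\end{proof}

\begin{proposition}[Joining paths]\label{P:join}
Let $U$ be bounded, open and connected, let $K\subset U$ be compact, and let $\delta,\eta>0$. There are $j$ and $C$ such that, if $t\ge j$ and $\mathcal H(t,g)$ holds, then with probability at least $1-\eta$:\\
(a) $D_t(z,z';U)\le g\,(\Psi_j(z)+\Psi_j(z')+Ca_t)$ for all $z,z'\in K$;\\
(b) every path $P\subset K$ of reach at least $\delta$ has $\ell_t(P)\ge a_t/C$;\\
(c) any two such paths $P,P'$ are joined by a path in $U$ of length at most $Cg\,(\ell_t(P)+\ell_t(P'))$.
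\end{proposition}

\begin{proof}
Enlarging $K$, we may assume it connected. Take $R$ with $U\subset B(0,R)$. Take $j$ so large that $\Reg_t(j,R)$ has probability at least $1-\eta/2$ and $3j^6e^{-j}<\min(\delta,\dist(K,\partial U))$. Cover $K$ by finitely many balls of radius $e^{-j}$ centered in $K$. For large $\beta$, they all contain $\beta$-thin points with probability at least $1-\eta/2$.

For (a), go from $z$ to $z'$ through thin points of overlapping balls, using \eqref{E:upper} and \eqref{E:thin}. Claim (b) follows from \eqref{E:lower}, (R1) and Lemma \ref{L:a}(i). By Lemma \ref{L:access}, a path as in (b) contains a point with $\Psi_j\le C\ell_t(P)$. So (c) follows from (a) and (b).
\end{proof}

\section{Mass transport and its consequences}\label{S:MT}

Let $\chi_z\in L^2(H)$ be the kernel such that $h_t(z)=W(\chi_z)$. Let $\nabla$ be the gradient with respect to $W$ in the sense of Malliavin calculus \cite{Nualart}. For a deterministic path $P$,
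\begin{equation}\label{E:grad}
\nabla\log\big(a_t+\ell_t(P)\big)=\xi\int\chi_z\,\nu_P(dz),\qquad\text{where }\ \nu_P(A)=\frac{\ell_t(P;A)}{a_t+\ell_t(P)} .
\end{equation}
The Poincar\'e inequality thus bounds the variance of a logarithmic distance by $Ct$, one unit for each level. We improve this in two ways. Mass transport reduces the contribution of level $k$ to about $1/k$, and shortcuts make the levels beyond $g^2$ negligible.

\subsection{A variance inequality}

Let $(\mathcal O_\tau)$ be the Ornstein--Uhlenbeck semigroup of $W$. For a random element $V$ of $L^2(H)$, put
\[
\mathcal E(V)=2\int_0^\infty e^{-2\tau}\,\E\|\mathcal O_\tau V\|^2\,d\tau\le\E\|V\|^2 .
\]
We use the identity $\Var G=\mathcal E(\nabla G)$ and Nelson's inequality $\|\mathcal O_\tau G\|_2\le\|G\|_{1+e^{-2\tau}}$; see \cite{Chatterjee,Nualart}.

Let $\nu=\nu[W]$ be a random measure on $\R^d$ of mass at most $1$. For $u\in\R^d$, define $\nu^u$ by translating the noise by $-u$, applying $\nu$, and translating the result by $u$. Let $\bar\nu$ be the average of $\nu^u$ over $u\in B(0,e^{-m})$.

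\begin{lemma}\label{L:MT}
(i) The restriction of $\int\chi_z\,\nu(dz)$ to $\R^d\times(e^{-k-1},e^{-k}]$ has squared norm at most $C\sup_z\nu(B(z,e^{-k}))$.\\
(ii) For every $k_1\ge2$,
\[
\mathcal E\Big(\int\chi_z\,\bar\nu(dz)\Big)\le C(m+\log k_1)+C\sum_{k_1<k<t}\E\sup_z\nu(B(z,e^{-k})).
\]
\end{lemma}

\begin{proof}
Cut the slab in (i) into blocks lying above the cubes of level $k$, and put $c_0=r_0+\sqrt d$. On the block above $v$, the kernel $\chi_z$ has norm at most $1$, and it vanishes unless $z\in B_{k,v}:=B(v,c_0e^{-k})$. These balls have bounded overlap, which gives (i).

For (ii), put $N_{k,v}=\bar\nu(B_{k,v})$, so that $\sum_vN_{k,v}\le C$. The contribution of level $k$ to $\mathcal E$ is at most
\begin{equation}\label{E:level}
2\int_0^\infty e^{-2\tau}\sum_v\|\mathcal O_\tau N_{k,v}\|_2^2\,d\tau .
\end{equation}
This is at most $\sum_v\E N_{k,v}^2\le C\,\E\sup_z\nu(B(z,e^{-k}))\le C$, which settles the levels $k\le m$ and $k>k_1$.

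For the other levels, let each $u\in\R^d$ send mass according to $\nu^u$. The transport $\pi(A\times A')=\E\int_A\nu^u(A')\,du$ is invariant under diagonal translations, and at most one unit leaves each unit of volume. The same bound holds for the incoming mass:
\[
\pi(\R^d\times A')=\E\int\nu(A'-u)\,du\le\Leb(A').
\]
Hence $\E N_{k,v}\le Ce^{-d(k-m)}$, and so $\sum_v\|N_{k,v}\|_1^2\le Ce^{-d(k-m)}$. With $\theta=\tanh\tau$, the inequalities of Nelson and H\"older give
\[
\sum_v\|\mathcal O_\tau N_{k,v}\|_2^2\le\Big(\sum_v\|N_{k,v}\|_1^2\Big)^{\theta}\Big(\sum_v\|N_{k,v}\|_2^2\Big)^{1-\theta}\le Ce^{-d(k-m)\theta}.
\]
So \eqref{E:level} is at most $C/(k-m)$, and we sum over $m<k\le k_1$.
\end{proof}

\subsection{Nearly optimal paths spend little time in small balls}

Put $L=\max(1,2r_0)$. The \emph{$j$-th shell} around $v$ is $\{z:L<e^j|z-v|<4L\}$. A \emph{crossing} of it is a path in $\{z:2L\le e^j|z-v|\le3L\}$ joining the two boundary spheres of this smaller set. The shell is \emph{$\Gamma$-joining} if any two crossings $P,P'$ are joined by a path in the shell of $\ell_t$-length at most $\Gamma(\ell_t(P)+\ell_t(P'))$.

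Let $\Shell_t(k,R)$ be the following event: for every site $v\in B(0,R+1)$ of level $k$, at least $k/20$ of the shells around $v$ with $j\in[k/4,k/2]\cap3\N$ are $C_1g$-joining.

\begin{lemma}\label{L:shell}
There are $C_1$ and $k_0$ such that, under $\mathcal H(t,g)$, we have $\PP[\Shell_t(k,R)]\ge1-C_Re^{-k}$ for all $R$ and all $k_0\le k\le t$.
\end{lemma}

\begin{proof}
Fix $v$ and $\eta>0$. By Proposition \ref{P:join}(c) and invariance, each of these shells is $C_\eta g$-joining for the length $\ell_{j,t}$ with probability at least $1-\eta$. By locality, these events are independent for $j\in3\N$. At least $k/100$ of them fail with probability at most $2^k\eta^{k/100}$, which is below $e^{-(d+1)k}$ for small $\eta$.

It remains to restore the field $h_j$. Let $G_i$ be the supremum over $B(v,4Le^{-i})$ of $e^{-i}$ times the norm of the spatial gradient of $h_{i,i+1}$. The $G_i$ are i.i.d.\ with Gaussian tails. The oscillation of $h_j$ on $B(v,4Le^{-j})$ is at most $8L\sum_{i<j}e^{i-j}G_i$. With probability at least $1-e^{-(d+1)k}$, the sum of these oscillations over $j\le k$ is at most $C'k$. Then at most $k/100$ of them exceed $100C'$. At least $k/12-1-k/50\ge k/20$ shells remain, and they are $C_\eta e^{100\xi C'}g$-joining. A union bound over $v$ ends the proof.
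\end{proof}

Let $\Delta(P,P')$ be the maximum of the Hausdorff distance between two paths and the distances between their corresponding endpoints. Call $P$ \emph{$(\Lambda,\delta)$-optimal} if, for every path $P'$,
\[
\log(a_t+\ell_t(P))\le\log(a_t+\ell_t(P'))+\Lambda\,\Delta(P,P')+\delta .
\]

\begin{lemma}\label{L:light}
Let $k_0\le k\le t$. On $\Shell_t(k,R)$, every $(\Lambda,\delta)$-optimal path $P\subset B(0,R)$ satisfies
\[
\sup_z\nu_P(B(z,e^{-k}))\le e^{-ck/g}+8L\Lambda e^{-k/4}+\delta .
\]
\end{lemma}

\begin{proof}
Consider a $C_1g$-joining shell of index $j\in[k/4,k/2]$ around a site $v$ nearest to $z$. Write $B_2=B(v,2Le^{-j})$ and $B_3=B(v,3Le^{-j})$. Each excursion of $P$ in $B_3$ that meets $B_2$ and has both ends on $\partial B_3$ begins and ends with a crossing. Shortcut it by joining these two crossings. Delete an initial or final excursion in $B_3$, and if $P\subset B_3$, replace $P$ by one of its points. The new path $P'$ has $\Delta(P,P')\le8Le^{-j}$ and
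\[
\ell_t(P')\le\ell_t(P)-\ell_t(P;B_2)+C_1g\,\ell_t(P;B_3\setminus B_2).
\]
Put $\gamma=8L\Lambda e^{-k/4}+\delta$. Optimality gives $\nu_P(B_2)\le C_1g\,\nu_P(B_3\setminus B_2)+\gamma$, that is,
\[
\nu_P(B_2)-\gamma\le\frac{C_1g}{1+C_1g}\big(\nu_P(B_3)-\gamma\big).
\]
Apply this to $k/20$ nested shells. The innermost ball contains $B(z,e^{-k})$.
\end{proof}

\section{Controlling distances between thin points}\label{S:control}

The main estimate of the paper is the following.

\begin{theorem}\label{T:ratio}
There is $g<\infty$ such that $b_t\le g\,a_t$ for all $t\ge0$.
\end{theorem}

It follows from the recursive inequality announced in \eqref{E:phi}.

\begin{proposition}\label{P:rec}
For $m$ large enough there is $g_0(m)$ such that, for $g\ge g_0(m)$ and $t\ge0$, the hypothesis $\mathcal H(t,g)$ implies $b_t\le\varphi(g)a_t$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:ratio} from Proposition \ref{P:rec}]
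Fix a large $m$, and increase $g_0$ so that $\varphi(g)\le g/2$ for $g\ge g_0$. By \eqref{E:apriori}, $g=\sup_{s\le t}b_s/a_s$ is finite. If $g\ge g_0$, the proposition applies to every $s\le t$ and gives $g\le g/2$. Hence $g<g_0$.
\end{proof}

\subsection{Sketch of the proof and notations}

We want to connect two thin points by a path that is cheap to travel along and cheap to enter at both ends. A shortest crossing has these properties, but its ends fall in two prescribed cubes of level $m$ only with probability of order $e^{-2dm}$. We raise this probability almost to one by concentration. In doing so we can afford a factor $g^{o(1)}$ in the length, but only a factor $e^{O(\eps m)}$ in the cost of entering. For this reason the cost of entering is averaged over many entry points, which makes it very stable.

Fix a large $m$, then a large $g$, and assume $\mathcal H(t,g)$. Put
\[
r=m^3e^{-m},\qquad \sigma=(\log g)^{2/3},\qquad n=\lceil(\log g)^{3/4}\rceil .
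\]
In this section, $o(1)$ refers to $g\to\infty$ at fixed $m$, uniformly in everything else. If $t<n$, then \eqref{E:apriori} gives $b_t/a_t\le g^{o(1)}\le\varphi(g)$. So we assume $t\ge n$.

The cost of entering a path at $z$, between levels $m$ and $n$, is measured by
\[
\Theta(z)=\max_{m\le k\le n}\Big\{\xi h_{m,k}(z)+\log\frac{a_{t-k}}{a_t}-2\eps k\Big\}-(\kappa+2\eps)m .
\]
Let $\mathcal M$ be the set of compactly supported probability measures $\mu$ with $\mu(\overline B(z,s))\le4s/r$ for all $z$ and $s$. Fix $x,y\in B(0,\rho)$ with $|x-y|\ge2$. The \emph{cost} of a triple $(P,\mu,\mu')$, where $P$ is a path and $\mu,\mu'\in\mathcal M$, is
\begin{align*}
&\frac1\sigma\log\Big(1+\frac{\ell_t(P)}{a_t}\Big)+\int\Theta^+\,d(\mu+\mu')
+\frac1r\max_{z\in\supp\mu}|z-x|+\frac1r\max_{z\in\supp\mu'}|z-y|\\
&\qquad+e^n\max_{z\in\supp(\mu+\mu')}\dist(z,P)+m\max_{p\in P}\dist(p,B(0,19\rho)).
\end{align*}
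Only the first two terms are random. Let $F=F_{x,y}$ be the infimum of the cost over all triples.

\begin{lemma}\label{L:seed}
There is a constant $s_0$ such that, for $m$ large and then $g$ large, $\PP[F\le s_0]\ge e^{-3dm}$.
\end{lemma}

\begin{lemma}\label{L:boost}
For $m$ large and then $g$ large, $\PP[F>\eps m]\le e^{-3dm}$.
\end{lemma}

We first deduce Proposition \ref{P:rec}, and then prove the two lemmas.

\subsection{Proof of Proposition \ref{P:rec}}

Choose a constant $\beta$ such that, with probability at least $1-\eta_0/3$, all points of $(T^0\cup T^1)\cap B(0,\rho)$ are $\beta$-thin and the ball $B((2\sqrt d+5)e_1,1)$ contains a $\beta$-thin point. Intersect this event with $\Reg_t(m,21\rho)$ and with the event that $F_{x,y}\le\eps m$ for all sites $x,y\in B(0,\rho)$ of level $m$ with $|x-y|\ge2$. By Lemmas \ref{L:reg} and \ref{L:boost}, the intersection has probability at least $1-\eta_0$. We show that on it, any two $\beta$-thin points $x_*,y_*\in B(0,\rho-1)$ with $|x_*-y_*|\ge3$ satisfy
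\begin{equation}\label{E:goal}
D_t(x_*,y_*;B(0,20\rho))\le\big(6e^{-m/2}g+e^{\sigma m}\big)a_t .
\end{equation}
Passing through the thin point of the auxiliary ball then gives $X_t\le\varphi(g)a_t$, and hence $b_t\le\varphi(g)a_t$.

Let $x,y$ be sites nearest to $x_*,y_*$, and take a triple $(P,\mu,\mu')$ of cost at most $2\eps m$. Then $P\subset B(0,20\rho)$, the diameter of $P$ is at least $1$, and $\ell_t(P)\le e^{\sigma m}a_t$.

\paragraph{Step 1: choice of an entry point.}
Put $r'=n^3e^{-n}$. Since $\mu\in\mathcal M$, Fubini's theorem gives $\int\ell_t(P;\overline B(z,2r'))\,\mu(dz)\le8r'\ell_t(P)/r$. By Markov's inequality, some $z\in\supp\mu$ satisfies both
\[
\Theta(z)\le6\eps m\qquad\text{and}\qquad \ell_t(P;\overline B(z,2r'))\le24\,r'\ell_t(P)/r .
\]
The path $P$ passes within $r'$ of $z$. Apply Lemma \ref{L:access} to a piece of reach $r'$ starting there, in one of the two directions. We obtain $z'\in P\cap\overline B(z,2r')$ with
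\[
\Psi_n(z')\le Ce^{-n/2}\,\ell_t(P)/r\le e^{-m/2}a_t ,
\]
where the last inequality holds for large $g$ because $n/\sigma\to\infty$.

\paragraph{Step 2: the levels between $m$ and $n$.}
Both $z$ and $z'$ lie within $m^5e^{-m}$ of $x_*$. As $x_*$ is thin, (R2) gives $\xi h_m(z)\le\beta-(\kappa-3\eps)m$. Together with the bound on $\Theta(z)$, this yields, for $m\le k\le n$,
\[
w_k(z)\le a_t\exp\big(\beta-k+2\eps k+11\eps m\big)\le a_t\,e^{\beta-(1-13\eps)k}.
\]
Also $w_k(z')\le e^{k^{3/4}}w_k(z)$ by (R2). With Step 1, we get $\Psi_m(z')\le2e^{-m/2}a_t$ for large $m$.

\paragraph{Step 3: conclusion.}
By \eqref{E:thin}, $\Psi_m(x_*)\le e^{-m/2}a_t$. So \eqref{E:upper} joins $x_*$ to $P$ inside $B(0,20\rho)$ with length at most $3ge^{-m/2}a_t$. The same holds for $y_*$, using $\mu'$. This proves \eqref{E:goal}.\qed

\subsection{Proof of Lemma \ref{L:seed}}

Choose $P$ as in the proof of Lemma \ref{L:a}. The event $E=\{Y_t\le a_t\}\cap\Reg_t(m,\rho)$ has probability at least $\eta_0/2$. Cut $P$ at the first times its distance from its start reaches a multiple of $r$. Each of the ranges of distances $[0,\frac14]$ and $[\frac34,1]$ accounts for at least $1/(5r)$ pieces. So on $E$ there are two pieces of reach at least $r$ and length at most $10ra_t$, whose starting points $x',y'$ satisfy $\frac12\le|x'-y'|\le\frac54$.

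Apply Lemma \ref{L:access} to the first piece, and let $\mu$ be the law of $\zeta(u)$ for $u$ uniform in $[0,r/2]$. Since $|\zeta(u)-x'|=u$, we have $\mu\in\mathcal M$. Define $\mu'$ likewise from the second piece. For $0\le\delta\le\log(6\rho)$, let $\Theta_\delta$ be defined like $\Theta$, with $h_{m+\delta,k+\delta}$ in place of $h_{m,k}$. By (R1) and (R2),
\[
\xi h_{m+\delta,k+\delta}\le\xi h_k+\eps k+(\kappa+2\eps)m\quad\text{on }P .
\]
Lemma \ref{L:access} therefore gives $\Theta_\delta(\zeta(u))\le\log(M(u)/a_t)$. The tail bound on $M$ then shows that, on $E$ and for all such $\delta$,
\begin{equation}\label{E:Theta}
\int\Theta_\delta^+\,d(\mu+\mu')\le C .
\end{equation}

By the pigeonhole principle, there are deterministic sites $x'',y''$ of level $m$ such that, with probability at least $ce^{-2dm}$, the event $E$ holds and their cubes contain $x',y'$. Let $S$ be a similarity with $Sx''=x$ and $Sy''=y$. Its ratio $e^\delta$ lies in $[1,6\rho]$.

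We evaluate the cost of $(SP,S_*\mu,S_*\mu')$ in the fields $h_{s+\delta,s'+\delta}\circ S^{-1}$, which have the original law. The image measures belong to $\mathcal M$ because $\delta\ge0$. The last two terms of the cost vanish. The third and fourth are bounded by a constant, and so is the second, by \eqref{E:Theta}.

Finally, the new length of $SP$ is $e^\delta\ell_{\delta,t+\delta}(P)$. Its ratio to $\ell_t(P)$ is tight, uniformly in $t$ and $\delta$, because $h_{t,t+\delta}$ is independent of $h_t$ and $\sup_{B(0,\rho)}|h_\delta|$ is tight. Since $\sigma\to\infty$, the first term is at most $1$ on $E$, outside an event of probability $o(1)$. Hence $\PP[F\le s_0]\ge ce^{-2dm}-o(1)$ for a constant $s_0$.\qed

\subsection{Proof of Lemma \ref{L:boost}}

We will show that, for $0\le s\le m-3$,
\begin{equation}\label{E:iso}
\PP[F\le s]\,\PP[F\ge s+3]\le Cm^{-3}\,\PP[s<F<s+3]+o(1).
\end{equation}

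\paragraph{Step 1: the lemma follows from \eqref{E:iso}.}
Put $p_i=\PP[F\le s_0+3i]$ for $0\le i\le I=\lfloor(\eps m-s_0)/3\rfloor$. If the lemma fails, Lemma \ref{L:seed} shows that all $p_i$ lie in $[e^{-3dm},1-e^{-3dm}]$. For large $g$ the error in \eqref{E:iso} is then absorbed, and $p_{i+1}-p_i\ge cm^3p_i(1-p_{i+1})$. This says that $p_i/(1-p_i)$ is multiplied by at least $1+cm^3$ at each step. So $(1+cm^3)^I\le e^{6dm}$, which is false for large $m$.

\paragraph{Step 2: averaging over translations.}
Let $F^u$ be $F$ evaluated in the noise translated by $-u$. Translating a triple by $|u|\le e^{-m}$ changes its deterministic terms by at most $1$, so $|F^u-F|\le1$. Let $\psi$ be smooth, equal to $0$ on $(-\infty,s+1]$ and to $1$ on $[s+2,\infty)$, with $0\le\psi'\le2$. Let $G$ be the average of $\psi(F^u)$ over $u\in B(0,e^{-m})$. Then $G=0$ on $\{F\le s\}$ and $G=1$ on $\{F\ge s+3\}$. The left side of \eqref{E:iso} is thus at most $\Var G$.

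Each cost is a continuous function of finitely many continuous fields. By separability, $F$ is the infimum over a deterministic sequence of triples. Let $F_N$ be the minimum over the first $N$ of them, let $(P_N,\mu_N,\mu_N')$ be the first minimizer, and define $G_N$ from $F_N$ as above. Then $F_N\downarrow F$ and $G_N\to G$ in $L^2$.

Almost surely, $\nabla F_N$ is the gradient of the cost of the minimizing triple. So $\nabla G_N=V_N+V_N'$, where $V_N$ comes from the term in $\Theta^+$ and $V_N'$ from the length. We have
\[
\Var G_N\le2\,\E\|V_N\|^2+2\,\mathcal E(V_N').
\]

\paragraph{Step 3: the cost of entering.}
Since $\mathfrak K\ge0$, the gradient of $\Theta^+(z)$ lies between $0$ and $\xi$ times the kernel of $h_{m,n}(z)$. For $\mu\in\mathcal M$, it follows that
\[
\Big\|\nabla\!\int\Theta^+d\mu\Big\|^2\le\xi^2\!\iint\Cov(h_{m,n}(z),h_{m,n}(z'))\,\mu(dz)\mu(dz')\le\xi^2\!\int_m^\infty\frac{8r_0e^{-v}}{r}\,dv\le\frac C{m^3}.
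\]
Thus $\|V_N\|$ is at most $Cm^{-3/2}$ times the average of $\psi'(F_N^u)$. By dominated convergence,
\[
\limsup_N\E\|V_N\|^2\le Cm^{-3}\,\PP[s<F<s+3].
\]

\paragraph{Step 4: the length.}
By \eqref{E:grad}, $V_N'=2\xi\sigma^{-1}\int\chi_z\,\bar\nu(dz)$ with $\nu=\frac12\psi'(F_N)\,\nu_{P_N}$. If $\nu\ne0$, then $F_N\le m$ and so $P_N\subset B(0,20\rho)$. Comparing with the triples $(P',\mu_N,\mu_N')$, we see that $P_N$ is $(\Lambda,\delta_N)$-optimal, with $\Lambda=\sigma(e^n+m)$ and $\delta_N=\sigma(F_N-F)\to0$. Apply Lemma \ref{L:MT}(ii) with $k_1=g^2$, together with Lemmas \ref{L:shell} and \ref{L:light}. There are finitely many levels $k<t$, so
\[
\limsup_N\mathcal E(V_N')\le\frac C{\sigma^2}\Big(m+\log g+\sum_{k>g^2}\big(e^{-ck/g}+\Lambda e^{-k/4}\big)\Big).
\]
The sum is $o(1)$ and $\sigma^2=(\log g)^{4/3}$, so the right side is $o(1)$. This proves \eqref{E:iso}.\qed

\section{Proof of tightness}\label{S:tight}

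We now prove Theorem \ref{T:tight}. From here on, $g$ is the constant of Theorem \ref{T:ratio}. The results of Sections \ref{S:settings} and \ref{S:MT} hold unconditionally, and constants may depend on $g$.

\subsection{Step 1: proof of (i)}

For bounded $t$ the claim is immediate, so let $t$ be large. A path from $K_1$ to $K_2$ begins with a piece of fixed reach inside a fixed ball. By Proposition \ref{P:join}(b), $a_t/D_t(K_1,K_2;U)$ is tight.

Conversely, for large $\beta$, both $K_1$ and $K_2$ contain $\beta$-thin points with high probability. Proposition \ref{P:join}(a), applied in a bounded connected open subset of $U$ containing them, and \eqref{E:thin} show that $D_t(K_1,K_2;U)/a_t$ is tight.

The choice $K_1=\overline B(0,1)$, $K_2=\overline B(0,3)\setminus B(0,2)$, $U=\R^d$ gives $c\le\mathfrak c_t/a_t\le C$. This proves (i). It also shows that it suffices to prove (ii) and (iii) for $\widehat D_t=D_t/a_t$.

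\subsection{Step 2: proof of (ii)}

For $x,y\in\mathbb Q^d$ and an integer $N\ge1$, let
\[
J_t=\inf_{x',y'}\big\{\log(1+\widehat D_t(x',y'))+N|x'-x|+N|y'-y|\big\}\in[0,N|x-y|].
\]
Suppose that all these Lipschitz envelopes converge along a sequence. They then converge for all real $x,y$, and $\log(1+\widehat D_t)$ converges in the sense of lower semicontinuous functions to the supremum over $N$ of their limits \cite[Chapter 9]{DalMaso}. By a diagonal argument, it is therefore enough to show that $(J_{t_i})$ is relatively compact in $L^2$.

Write $J_t$ as an infimum over paths $P$, and define $J_t^R$ by adding the term $\max_{p\in P}\dist(p,B(0,R))$, where $R>|x|$. Lemma \ref{L:a}(iii) gives $\sup_t\PP[J_t\ne J_t^R]\to0$ as $R\to\infty$. So we may consider $J_t^R$ for a fixed $R$. Only paths in a deterministic ball $B$ matter for this variable.

Let $\mathcal F_j$ be generated by the noise in $\{y>e^{-j}\}$. Approximate $J_t^R$ by finite minima as in the proof of Lemma \ref{L:boost}. The minimizers are $(2N+1,\delta)$-optimal with $\delta\to0$. The Poincar\'e inequality in the remaining noise, with Lemmas \ref{L:MT}(i), \ref{L:shell} and \ref{L:light}, gives
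\[
\big\|J_t^R-\E[J_t^R\mid\mathcal F_j]\big\|_2^2\le C\sum_{k\ge j}e^{-ck}\qquad(k_0\le j\le t).
\]
Moreover $\E[J_t^R\mid\mathcal F_j]=\Phi_t(h_j)$, where the functions $\Phi_t$ on $C(\overline B)$ are uniformly bounded and $\xi$-Lipschitz. As $C(\overline B)$ is separable, any sequence of them has a pointwise convergent subsequence. So, for each $j$, these conditional expectations form a relatively compact subset of $L^2$. The claim follows.

\subsection{Step 3: proof of (iii)}\label{S:limit}

Let $\widehat D_{t_i}\to D$ almost surely, and fix $\eta>0$. For each integer $R\ge1$, choose constants so that, for all large $t$, the following hold together with probability at least $1-\eta2^{-R}$:
\begin{itemize}
\item $\Reg_t(j_R,R)$, and $\Shell_t(k,R)$ for all $j_R\le k\le t$;
\item the conclusions of Proposition \ref{P:join} for $K=\overline B(0,R)$, $U=B(0,R+1)$ and $\delta=1/R$;
\item the event of Lemma \ref{L:a}(iii).
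\end{itemize}
By Fatou's lemma, with probability at least $1-\eta$ there is a random subsequence along which, for every $R$, these estimates eventually hold. We argue along it, and measure lengths in units of $a_{t_i}$. By the last item, paths of bounded length starting in a bounded set stay in a bounded set.

Clearly $D$ is symmetric and vanishes on the diagonal. By Proposition \ref{P:join}(b), $D(x,y)$ is bounded below by a positive constant when $x$ is bounded and $|x-y|$ is bounded below. If $D(x,y)<\infty$, there are \emph{approximating paths}, whose endpoints tend to $x,y$ and whose lengths tend to $D(x,y)$.

\emph{Triangle inequality.} Let $x,y,z$ be distinct, with $D(x,y)$ and $D(y,z)$ finite. Fix a large $k$ and a site of level $k$ nearest to $y$. Eventually, the approximating paths for $(x,y)$ and $(y,z)$ both cross the $k/20$ disjoint joining shells around this site. In one of these shells, the two crossings carry at most a fraction $20/k$ of the total length. Joining them there gives
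\[
D(x,z)\le(1+20C_1g/k)\big(D(x,y)+D(y,z)\big),
\]
and we let $k\to\infty$.

\emph{Completeness.} A $D$-Cauchy sequence $(x_l)$ is bounded, and the lower bound above makes it Cauchy for the Euclidean distance. Let $x$ be its limit. Lower semicontinuity gives $D(x_l,x)\le\liminf_{l'}D(x_l,x_{l'})$, which tends to $0$.

\emph{Geodesics.} Let $0<D(x,y)<\infty$. Parametrize the approximating paths on $[0,1]$, proportionally to length. They are equicontinuous by Proposition \ref{P:join}(b). A uniform limit $P$ satisfies $D(P(u),P(u'))\le|u-u'|\,D(x,y)$, and the triangle inequality forces equality.

\emph{Non-singular points.} By \eqref{E:thin} and Proposition \ref{P:join}(a), any two thin points are at finite distance. Hence the non-singular points are dense. Finally, suppose that $D(x,x')$ and $D(y,y')$ are finite, with $x'\ne x$ and $y'\ne y$. Proposition \ref{P:join}(c) joins the two approximating paths at bounded cost, so $D(x,y)<\infty$.

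Since $\eta$ is arbitrary, Theorem \ref{T:tight} is proved.

\section{The distance exponent and the singular points}\label{S:exp}

This section proves Theorem \ref{T:exp}.

\subsection{Step 1: existence of the exponent}

We claim that, for $1\le k\le t$,
\begin{equation}\label{E:mult}
|\log a_t-\log a_{t-k}-\log a_k|\le Ck^{3/4}.
\end{equation}
By Lemma \ref{L:a}(i), we may take $k$ large. With probability greater than $1-\eta_0$, the event $\Reg_t(k,\rho)$ holds and every path in $B(0,\rho)$ of reach at least $1/2$ has $\ell_t\ge ca_t$ and $\ell_k\ge ca_k$. We work on this event.

Let $P$ be a path of reach $1$ starting in $[-\frac12,\frac12]^d$. Let $z_0$ be its start, and let $z_{i+1}$ be its first point after $z_i$ at distance $k^2e^{-k}$ from $z_i$. This defines $z_0,\dots,z_l$. Put $\Sigma=\sum_{i<l}e^{-k}e^{\xi h_k(z_i)}$. By \eqref{E:lower} and (R2),
\[
\ell_t(P)\ge e^{-k^{3/4}}a_{t-k}\Sigma,\qquad \ell_k(P)\ge e^{-k^{3/4}}\Sigma .
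\]
The polygonal path through the $z_i$ has $\ell_k$-length at most $e^{2k^{3/4}}\Sigma$. By \eqref{E:hub}, some path through the $o_k(z_i)$ has $\ell_t$-length at most $2ge^{2k^{3/4}}a_{t-k}\Sigma$. Both paths have reach at least $1/2$. Hence
\[
Y_t\ge ce^{-3k^{3/4}}a_{t-k}a_k,\qquad Y_k\ge ce^{-3k^{3/4}}a_t/a_{t-k}.
\]
Our event meets each of $\{Y_t\le a_t\}$ and $\{Y_k\le a_k\}$, which proves \eqref{E:mult}.

Iterating \eqref{E:mult}, we find that every limit point of $t^{-1}\log a_t$ lies within $Ck^{-1/4}$ of $k^{-1}\log a_k$. So the limit exists, and we call it $-(1-\xi q)$. It follows that $\log a_t=-(1-\xi q)t+O(t^{3/4})$ and, uniformly in $t\ge k\ge1$,
\begin{equation}\label{E:w}
w_k(z)=a_t\exp\big(\xi(h_k(z)-qk)+O(k^{3/4})\big).
\end{equation}

\subsection{Step 2: distances between fixed points}

With probability close to one, $|h_k(0)|$ and $|h_k(e_1)|$ are at most $Ck^{3/4}$ for all $k\ge1$. Combine this with \eqref{E:w}, with Proposition \ref{P:join}(a) and (b), and with \eqref{E:lower} for $k=\lfloor t\rfloor$. For large $t$ we obtain
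\[
c\max\big(1,e^{-\xi qt-Ct^{3/4}}\big)\le\frac{\lambda_t}{a_t}\le C\sum_{0\le k\le t}e^{-\xi qk+Ck^{3/4}} .
\]
If $q>0$, the ratio is bounded above and below, and $Q=q$. If $q\le0$, then $\lambda_t=e^{-t+o(t)}$ and $Q=0$. This proves (i).

\subsection{Step 3: proof of (ii)}

We argue along the subsequence of Section \ref{S:limit}. If $\limsup h_k(z)/k<q$, then \eqref{E:w} shows that $\Psi_j(z)/a_t$ is bounded in $t$. By Proposition \ref{P:join}(a), $z$ is at finite distance from every thin point.

In the other direction, \eqref{E:lower}, \eqref{E:w} and the continuity of $h_k$ give
\[
D(z,z')\ge\exp\big(\xi(h_k(z)-qk)-Ck^{3/4}\big)
\]
for all $z'\ne z$ and all large $k$. So $z$ is singular if $\limsup h_k(z)/k>q$.

If $q<\sqrt{2d}$, the thick points with a parameter $\alpha\in(\max(q,0),\sqrt{2d})$ form a dense set of singular points. The statements on Lebesgue measure follow from Fubini's theorem, since $h_k(z)/k\to0$ almost surely for each fixed $z$. This completes the proof.

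\bigbreak

Our estimates do not compare different subsequences, and they are too coarse to describe the topology when $q=\sqrt{2d}$. The planar results \cite{DG2,DG3} suggest the following.

\begin{conj}
Let $d\ge3$ and $q\le\sqrt{2d}$. Then $\mathfrak c_t^{-1}D_t$ converges in probability as $t\to\infty$. When $q=\sqrt{2d}$, the limit induces the Euclidean topology.
\end{conj}

\section{Appendix: first properties of the model}

\subsection{Proof of Lemma \ref{L:reg}}

There are at most $C_Re^{dk}$ relevant sites of level $k$. By \eqref{E:peierls}, (R3) fails at level $k$ with probability at most $C_Re^{-k}$.

For a site $v$, consider $h_s(z')-h_k(v)$ for $s\in[k,k+\log k]$ and $|z'-v|\le2k^6e^{-k}$. This Gaussian process has variance at most $C\log k$. For $u\le1$, its index set is covered by $(k/u)^C$ balls of radius $u$ for its canonical metric. By Dudley's bound, its expected supremum is at most $C\log k$. By the Borell--TIS inequality, (R2) fails at level $k$ with probability at most $C_Re^{dk}\exp(-ck^{3/2}/\log k)$.

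Finally, $\PP[\xi|h_k(v)|>(\kappa+\eps/2)k]\le2e^{-(d+c)k}$, and (R2) extends this bound from the sites to all points, giving (R1). The three failure probabilities are summable in $k$.\qed

\subsection{A percolation lemma}

In this subsection, distances in $\Z^d$ refer to the supremum norm. Sets connected by chains are called \emph{$*$-connected}, while \emph{connected} refers to nearest-neighbor paths.

\begin{lemma}\label{L:perc}
Suppose that $\Z^d$ contains no chain of $k$ bad sites. Then there is a set $\mathcal G$ of good sites that meets every $*$-connected set of diameter at least $k$. Moreover, any nearest-neighbor path between two sites of $\mathcal G$ can be replaced by a chain in $\mathcal G$ with the same endpoints, staying within distance $k$ of the path.
\end{lemma}

\begin{proof}
For a $*$-connected component $A$ of bad sites, let $\widehat A$ be the complement of the infinite connected component of $\Z^d\setminus A$. Its diameter is less than $k$. Let $\partial A$ be the set of sites outside $\widehat A$ adjacent to $\widehat A$, or equivalently to $A$. These sites are good. The exterior boundary $\partial A$ of a finite $*$-connected set is connected \cite[Lemma 2.23]{Kesten}; see also \cite{Timar}.

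Let $\mathcal G$ be the complement of the union of the sets $\widehat A$. If $\partial A$ meets $\widehat{A'}$, then it lies in $\widehat{A'}$, being connected and good. In that case $\widehat A\subsetneq\widehat{A'}$. So $\partial A\subset\mathcal G$ whenever $\widehat A$ is maximal for inclusion.

Every site outside $\mathcal G$ belongs to a maximal $\widehat A$. A $*$-connected set of diameter at least $k$ that meets $\widehat A$ must leave it through $\partial A$. This is the first claim. For the second, when the path first enters a maximal $\widehat A$, follow $\partial A$ to the site after its last visit to $\widehat A$, and repeat.
\end{proof}

\subsection{Proof of Proposition \ref{P:chain}}

Apply Lemma \ref{L:perc} at each level $k\in[j,t]$, declaring good the sites outside $B(0,R+1)$, and call the result $\mathcal G_k$. Only sites inside $B(0,R+1)$ are used below.

A path from $z$ to $\partial B(z,k^2e^{-k})$ meets a cube of $\mathcal G_k$ before leaving $B(z,k^2e^{-k}/2)$. By property (a) of good sites and (R2), it then pays at least $e^{-k^{3/4}}w_k(z)$. This is \eqref{E:lower}.

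Call \emph{hub of level $k$} a point of $T^k$ in a cube of $\mathcal G_k$. By (c), every such cube contains a hub, so we can choose a hub $o_k(z)\in B(z,k^2e^{-k})$. Take two hubs of level $k$ in $B(z,2k^5e^{-k})$. Their sites are joined by a chain of $\mathcal G_k$ in $B(z,Ck^5e^{-k})$, which has at most $Ck^{5d}$ sites. By (b), $\mathcal H(t,g)$ and (R2), hubs of consecutive cubes are at distance at most $ge^{k^{3/4}}w_k(z)$ inside $B(z,k^6e^{-k})$. So the two hubs are at distance at most
\begin{equation}\label{E:move}
Ck^{5d}g\,e^{k^{3/4}}w_k(z)\le\tfrac14\,g\,e^{2k^{3/4}}w_k(z)
\end{equation}
inside that ball. This proves \eqref{E:hub}.

Now let $k+1\le t$. By Lemma \ref{L:perc}, the ball $B(z,Ck^3e^{-k})$ contains a chain of $\mathcal G_k$ of diameter at least $k^3e^{-k}$. The union of its cubes is connected, so it meets a cube of $\mathcal G_{k+1}$. A hub of the latter cube lies within $2\sqrt d\,e^{-k}$ of a site of the chain. By (b), its distance to a hub of that site is also at most \eqref{E:move}, and it belongs to $B(z,2(k+1)^5e^{-k-1})$.

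We can therefore descend from $o_k(z)$, level by level, to $o_i(z)$ with $i=\lfloor t\rfloor$. By (R2) and \eqref{E:apriori}, the segment from $o_i(z)$ to $z$ has length at most $Ci^2e^{i^{3/4}}w_i(z)$. The whole descent costs at most $\frac34g\Psi_k(z)$. Doing the same for $z'$, and joining $o_k(z)$ to $o_k(z')$ at the cost \eqref{E:move}, we obtain \eqref{E:upper}.\qed

\begin{thebibliography}{99}
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31, 2003.
\bibitem{Chatterjee} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{CZ} A. A. Contreras Hip and Z. Zhuang. Weak exponential metrics for high-dimensional log-correlated Gaussian fields. arXiv:2512.06292.
\bibitem{DalMaso} G. Dal Maso. \emph{An Introduction to $\Gamma$-Convergence}. Birkh\"auser, 1993.
\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.
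\bibitem{DD} J. Ding and A. Dunlap. Liouville first-passage percolation: subsequential scaling limits at high temperature. \emph{Ann. Probab.} 47, 2019.
\bibitem{DG} J. Ding and E. Gwynne. Tightness of supercritical Liouville first passage percolation. \emph{J. Eur. Math. Soc.} 25, 2023.
\bibitem{DG2} J. Ding and E. Gwynne. Uniqueness of the critical and supercritical Liouville quantum gravity metrics. \emph{Proc. Lond. Math. Soc.} 126, 2023.
\bibitem{DG3} J. Ding and E. Gwynne. The critical Liouville quantum gravity metric induces the Euclidean topology. arXiv:2108.12067.
\bibitem{DGZ} J. Ding, E. Gwynne and Z. Zhuang. Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension. arXiv:2310.03996.
\bibitem{thick} J. Ding, E. Gwynne and Z. Zhuang. Percolation of thick points of the log-correlated Gaussian field in high dimensions. arXiv:2410.22075.
\bibitem{Flammant} L. Flammant. The Directed Spanning Forest in the hyperbolic space. arXiv:1909.13731.
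\bibitem{local} E. Gwynne and J. Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70, 2020.
\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
\bibitem{Kahane} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.
\bibitem{Kesten} H. Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de Saint-Flour XIV}, Lecture Notes in Math. 1180. Springer, 1986.
\bibitem{Nualart} D. Nualart. \emph{The Malliavin Calculus and Related Topics}, second edition. Springer, 2006.
\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.
\bibitem{Talagrand} M. Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.} 22, 1994.
\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
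\end{thebibliography}

\end{document}
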